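\documentclass[12pt, a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[hmargin=30mm, vmargin=25mm]{geometry}
\usepackage{amsfonts,amssymb,enumerate,hyperref}

\newtheorem{cor}{Corollary}[section]
\newtheorem{te}[cor]{Theorem}
\newtheorem{p}[cor]{Proposition}
\newtheorem{qu}[cor]{Question}
\newtheorem{lemma}[cor]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[cor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[cor]{Remark}
\newtheorem{ex}[cor]{Example}

\newcommand{\nz}{\mathbb{N}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Stability in permutations and splittings over finite subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
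We prove that a finite graph of groups with finite edge groups is stable in permutations if its vertex groups are amenable and stable, and flexibly stable if they are residually finite and flexibly stable. We give a condition on action traces under which an amenable group can be amalgamated with every residually finite stable group without losing stability. It is necessary and sufficient when the amalgamated finite subgroup is abelian. In general, stability is preserved neither by amalgamation over a finite subgroup nor by semidirect product with $\zz_2$. In particular, there is a finitely presented group which is flexibly stable but not stable. The counterexamples come from a constraint stability theorem for a right-angled Coxeter group.
\end{abstract}
\maketitle

\section{Introduction}

For permutations $p,q$ in the symmetric group $S_n$, let $d_H(p,q)$ be the proportion of points at which they differ. A group is \emph{stable in permutations}, briefly \emph{stable}, if permutations that almost satisfy its relations are $d_H$-close to permutations that satisfy them exactly, uniformly in $n$. It is \emph{flexibly stable} if this holds when the exact solution may use $o(n)$ additional points.

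Consider an almost solution for $G_1*_HG_2$, where $G_1,G_2$ are stable and $H$ is finite. Correcting the two factors separately gives two actions of $H$ which nearly coincide. They need not be isomorphic, and then they cannot be glued. The problem is whether this small discrepancy can be removed.

Lazarovich and Levit \cite{LL} removed it for graphs of finite groups, proving that finitely generated virtually free groups are stable. Arzhantseva and P\u aunescu \cite[Theorems 5.20 and 6.2]{AP23} proved that $G_1*_HG_2$ is stable when $G_1$ is stable and $G_2$ is amenable, under three further hypotheses: $G_2$ has countably many subgroups, its almost normal subgroups are profinitely closed, and every action of $H$ on a finite set extends to $G_2$. The last one holds when $H$ is a retract of $G_2$. Gerasimova and Shchepin \cite{GS} obtained stability of amalgams and HNN extensions over finite normal subgroups, and flexible stability over finite almost normal subgroups and for doubles.

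Our first result allows arbitrary finite edge groups, embedded in an arbitrary way.

\begin{te}[Theorems \ref{te:flex} and \ref{te:amen}]\label{A}
Let $G$ be the fundamental group of a finite graph of countable groups with finite edge groups.
\begin{enumerate}[(i)]
\item If the vertex groups are amenable and stable, then $G$ is stable.
\item If the vertex groups are residually finite and flexibly stable, then $G$ is flexibly stable.
\end{enumerate}
\end{te}

Residual finiteness cannot simply be omitted from (ii), see Proposition \ref{p:nonsofic}. The next result allows a non-amenable factor and still gives stability.

\begin{te}[Theorems \ref{te:ext} and \ref{te:iff}]\label{B}
Let $H$ be a finite subgroup of a countable amenable group $G_2$. Suppose that $G_2$ is stable and that every action trace of $H$ extends to $G_2$. Then $G_1*_HG_2$ is stable for every countable residually finite stable group $G_1\geqslant H$. If $H$ is abelian, both hypotheses are necessary for this conclusion.
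\end{te}

Corollary \ref{cor:general} is the version for an arbitrary stable $G_1$. It contains the theorems of \cite{AP23} quoted above.

One would like to drop all these hypotheses and conclude that stable groups are closed under amalgamation over finite subgroups. This is false.

\begin{te}[Corollary \ref{cor:dih}, Theorems \ref{te:retract} and \ref{te:semi}]\label{C}
For each of the following statements, there is a finitely presented, residually finite, stable group $G$ satisfying it.
\begin{enumerate}[(i)]
\item An amalgam over $\zz_2\times\zz_2$ of $G$ and the dihedral group of order $8$ is not stable.
\item An amalgam of two copies of $G$ over a retract $\zz_2\times\zz_2$ is not stable.
\item A semidirect product $G\rtimes\zz_2$ is not stable.
\end{enumerate}
\end{te}

By (ii), amenability is essential in \cite[Theorem 6.2]{AP23}. Part (iii) answers \cite[Question 7.9]{AP23} in the negative and shows that stability is not a commensurability invariant. Theorems \ref{A} and \ref{C} together give:

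\begin{cor}\label{D}
There is a finitely presented residually finite group which is flexibly stable but not stable.
\end{cor}

Flexible stability was introduced by Becker and Lubotzky \cite{BL}. To our knowledge, no example separating the two notions was known, cf.\ \cite[Section 1]{GS}. The main technical ingredient of Theorem \ref{C} is a positive result on constraint stability, a notion due to \cite{AP18}.

\begin{te}[Theorem \ref{te:cox}]\label{E}
The right-angled Coxeter group of a path $s_0,s_1,\dots,s_7$ is $\vp$-constraint stable for every homomorphism $\vp\colon\langle s_0,s_7\rangle\to\Pi_kS_{n_k}$.
\end{te}

Amalgamating this group along two involutions $u=s_0$, $v=s_7$ therefore preserves stability. At the same time it bounds the failure of the relation $u=v$ by the supports of the seven torsion elements $s_{j-1}s_j$. We combine this bound with the rigidity of finite actions of $SL_3(\zz)$.

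Section \ref{s:prel} collects notation and known results. Sections \ref{s:graphs} and \ref{s:ext} contain the positive results on splittings over finite groups. Theorem \ref{E} is proved in Section \ref{s:cox}, and the counterexamples are built in Section \ref{s:unstable}. Section \ref{s:open} treats non-sofic vertex groups and lists what remains open.

\section{Preliminaries}\label{s:prel}

All groups are countable, apart from products and ultraproducts of symmetric groups. We fix a non-principal ultrafilter $\omega$ on $\nz$. Limits in $k$, the symbols $o$ and $O$, and the words ``almost all $k$'' refer to $\omega$. We write $[n]=\{1,\dots,n\}$, and $\nc K$ for a normal closure. If a group acts on a set, then $\supp g$ is the set of points moved by $g$, and $\supp A=\bigcup_{g\in A}\supp g$.

\subsection{Sofic morphisms}
Let $n_k\to\infty$, and let $Q\colon\Pi_kS_{n_k}\to\Pi_{k\to\omega}S_{n_k}$ be the projection onto the metric ultraproduct, whose distance is $d_\omega=\lim d_H$. If $m_k/n_k\to1$, we identify the ultraproducts for $(m_k)$ and $(n_k)$ in the natural way.

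\begin{de}[Lifts and stability]
A \emph{sofic morphism} is a homomorphism $\theta\colon G\to\Pi_{k\to\omega}S_{n_k}$. A \emph{lift} of $\theta$ is a homomorphism $\rho=(\rho_k)_k\colon G\to\Pi_kS_{n_k}$ with $Q\circ\rho=\theta$.
\begin{enumerate}[(i)]
\item $G$ is \emph{stable} if each of its sofic morphisms has a lift.
\item $G$ is \emph{flexibly stable} if each has a lift after $n_k$ is replaced by suitable $m_k\geqslant n_k$ with $m_k/n_k\to1$.
\item Given $H\leqslant G$ and a homomorphism $\vp\colon H\to\Pi_kS_{n_k}$, the group $G$ is \emph{$\vp$-constraint stable} if each sofic morphism extending $Q\circ\vp$ has a lift extending $\vp$.
\end{enumerate}
\end{de}

Stability has the following equivalent uniform form \cite[Theorem 4.2]{AP15}, \cite[Lemma 3.1]{Io}. For every finite $F\subseteq G$ and $\eta>0$ there are a finite $F'\subseteq G$ and $\delta>0$ such that every map $G\to S_n$ which is $\delta$-multiplicative on $F'$ is $\eta$-close on $F$ to a homomorphism. Finite groups are stable \cite{GR}, and sofic stable groups are residually finite \cite{GR,AP15}.

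\begin{lemma}\label{l:closed}
A pointwise limit of sofic morphisms having lifts has a lift. The same holds for lifts extending a given $\vp$.
\end{lemma}
\begin{proof}
Exhaust $G$ by finite sets $F_j$, and represent the limit by maps $\theta_k\colon G\to S_{n_k}$. There are lifts $\rho^j$ and decreasing sets $\Omega_j\in\omega$ with empty intersection such that $\rho^j_k$ is $1/j$-close to $\theta_k$ on $F_j$ for $k\in\Omega_j$. Use $\rho^j_k$ for $k\in\Omega_j\setminus\Omega_{j+1}$, and $\rho_k^1$ for $k\notin\Omega_1$.
\end{proof}

\subsection{Action traces}
The \emph{action trace} of a probability measure preserving action of $G$ assigns to each finite $F\subseteq G$ the measure of the set of common fixed points of $F$ \cite{AP23}. Finite $G$-sets carry the uniform measure. A sofic morphism $\theta$ acts on the Loeb space of the sets $[n_k]$, and so has an action trace $Tr_\theta$. The next statement is \cite[Observation 3.4, Theorems 3.9 and 3.13]{AP23}. It goes back to Newman and Sohler \cite{NS} and to Becker, Lubotzky and Thom \cite{BLT}.

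\begin{te}\label{te:known}
\begin{enumerate}[(i)]
\item If an action trace is a limit of traces of finite $G$-sets, then these sets can be chosen of any prescribed sizes $m_k\to\infty$.
\item Let $G$ be amenable and $\theta$ be a sofic morphism. If $X_k$ are $G$-sets of size $n_k$ whose traces converge to $Tr_\theta$, then $\theta$ has a lift $\rho$ with $\rho_k\cong X_k$.
\item An amenable group is stable if and only if each of its action traces is a limit of traces of finite $G$-sets.
\end{enumerate}
\end{te}

\subsection{Types and gluing}
Let $H$ be finite. The \emph{type} $\tau_H(X)$ of a finite $H$-set is the integer vector which records the number of orbits isomorphic to $H/K$, for each conjugacy class of subgroups $K$. The numbers $|X^K|$ of $K$-fixed points are linear functions of the type. They form a basis of such functions, since Burnside's table of marks is triangular. In particular the \emph{size} $|X|$ is a linear function of the type.

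Action traces of $H$ correspond to non-negative real type vectors of size $1$. Thus a sofic morphism $\theta$ of $H$ has a type $\tau_H(\theta)$, which is continuous in $\theta$ and equals $\lim\tau_H(\rho_k)/n_k$ for every lift $\rho$.

Let $\GG$ be a finite connected graph of groups, with vertex groups $G_v$ and finite edge groups $H_e$. Each $H_e$ is embedded in the groups at the two ends $e^+,e^-$ of $e$. For a tuple $X=(X_v)_v$ of finite, possibly empty, $G_v$-sets, put
\[\partial X=\big(\tau_{H_e}(X_{e^+})-\tau_{H_e}(X_{e^-})\big)_e.\]
This is the boundary map of \cite{LL}. The following gluing argument appears in various forms in \cite{LL,AP23,GS}.

\begin{lemma}\label{l:glue}
There is a constant $C=C(\GG)$ with the following property. Let $\theta$ be a sofic morphism of $\pi_1\GG$. Let $\rho_v\colon G_v\to\Pi_kS_{n_k}$ be homomorphisms such that $\partial(\rho_{v,k})_v=0$ for almost all $k$, and $d_\omega(Q\rho_v(h),\theta(h))\leqslant\eta$ for all $h$ in the edge groups at $v$. Then there is a homomorphism $\rho\colon\pi_1\GG\to\Pi_kS_{n_k}$ such that $Q\rho$ is $C\eta$-close to $Q\rho_v$ on each $G_v$, and $C\eta$-close to $\theta$ on the stable letters.

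In particular, if each $\rho_v$ lifts $\theta|_{G_v}$, then $\rho$ can be taken to lift $\theta$.
\end{lemma}
\begin{proof}
Given two isomorphic actions of a finite group on $[n]$, the set where they agree entirely is invariant under both. The actions on its complement are isomorphic, so a permutation supported on that complement conjugates one action to the other.

Moving away from a root of the maximal tree, use this to conjugate each $\rho_v$ so that it agrees on the edge group with the action at the preceding vertex. For each remaining edge, take a representative of the $\theta$-image of its stable letter. Correct it in the same way, so that it intertwines the two actions of the edge group. All the correcting permutations are at distance $O(\eta)$ from the identity.
\end{proof}

\section{Graphs of stable groups}\label{s:graphs}

We keep the notation $\GG$, and call $\GG$ \emph{separable} if each vertex group has a finite quotient into which the adjacent edge groups inject. Cones of types were used for stability in \cite{LL,GS}. The new point is that, in the separable case, every discrepancy can be cancelled.

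\begin{lemma}\label{l:group}
If $\GG$ is separable, then the monoid of all vectors $\partial X$ is a group.
\end{lemma}
\begin{proof}
Consider the subgroups of the edge groups at $v$, as subgroups of $G_v$. Call two of them equivalent if their images are conjugate in every finite quotient of $G_v$. Equivalent subgroups have equally many fixed points in each finite $G_v$-set. Choose a finite quotient $P_v$ of $G_v$ into which the edge groups inject and in which inequivalent subgroups are not conjugate. In particular, equivalent subgroups have the same order.

Let $\ell$ be a real linear functional which is non-negative on the monoid. Write it as a combination of the differences $|X_{e^+}^K|-|X_{e^-}^K|$, with $K\leqslant H_e$, and collect equivalent subgroups:
\[\ell(\partial X)=\sum_v\sum_{[K]}b_{v,[K]}\,|X_v^K|.\]
Each difference contributes opposite coefficients to two subgroups of the same order. Hence, for every $j$, the coefficients $b_{v,[K]}$ with $|K|=j$ sum to zero.

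Suppose that some coefficient is non-zero, and let $j$ be the least order for which this happens. Then $b_{v,[K]}<0$ for some $v$ and some $K$ of order $j$. Take $X_v=P_v/K$, and let the other sets be empty. A subgroup of order at least $j$ fixes a point of $P_v/K$ only if it is conjugate to $K$ in $P_v$. Thus $\ell(\partial X)=b_{v,[K]}|X_v^K|<0$, a contradiction.

So every functional which is non-negative on the monoid vanishes on it, and the convex cone spanned by the monoid is a linear subspace. For $b$ in the monoid, $-b$ is then a non-negative combination of elements of the monoid, and the coefficients can be taken rational. Hence $-mb$ is in the monoid for some integer $m\geqslant1$, and so is $-b=-mb+(m-1)b$.
\end{proof}

\begin{te}\label{te:flex}
If $\GG$ is separable and its vertex groups are flexibly stable, then $\pi_1\GG$ is flexibly stable.
\end{te}
\begin{proof}
Let $\theta$ be a sofic morphism of $\pi_1\GG$. Lift each $\theta|_{G_v}$ to $G_v$-sets $X_{v,k}\supseteq[n_k]$ of size $n_k+o(n_k)$. The two actions of an edge group represent conjugate sofic morphisms, so $\partial X_k=o(n_k)$.

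The group in Lemma \ref{l:group} is free abelian of finite rank. Fix tuples whose boundaries are the elements of a basis and their negatives. Taking disjoint unions of these, we get tuples $Z_k$ of total size $o(n_k)$ with $\partial Z_k=-\partial X_k$. Then $\partial(X_k\sqcup Z_k)=0$. Since $\GG$ is connected, the sets $X_{v,k}\sqcup Z_{v,k}$ have a common size $m_k=n_k+o(n_k)$. They still lift the morphisms $\theta|_{G_v}$, and Lemma \ref{l:glue} applies.
\end{proof}

For amenable groups, flexible stability implies stability \cite{Io}. The same resizing argument works when only the vertex groups are amenable.

\begin{te}\label{te:amen}
If the vertex groups of $\GG$ are amenable and stable, then $G=\pi_1\GG$ is stable.
\end{te}
\begin{proof}
The vertex groups are sofic and stable, hence residually finite. Let $\theta$ be a sofic morphism of $G$. By Theorem \ref{te:flex}, $Tr_\theta$ is a limit of traces of finite $G$-sets $X_k$. By Theorem \ref{te:known}(i), we may take $|X_k|=n_k$. By Theorem \ref{te:known}(ii), each $\theta|_{G_v}$ has a lift $\rho_v$ with $\rho_{v,k}$ isomorphic to the restriction of $X_k$ to $G_v$. These restrictions come from one $G$-set, so $\partial(\rho_{v,k})_v=0$. Apply Lemma \ref{l:glue}.
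\end{proof}

\begin{ex}
The first Grigorchuk group is amenable, and it is stable by \cite{Zh}. So every amalgam of two copies of it over a finite subgroup is stable, as is every HNN extension of it along an isomorphism of finite subgroups.
\end{ex}

\section{Trace extension property}\label{s:ext}

\begin{de}[Trace extension property]
Finite subgroups $H_1,\dots,H_r$ of $G$ have the \emph{trace extension property} if any action traces of $H_1,\dots,H_r$ are the restrictions of a single action trace of $G$.
\end{de}

\begin{rem}\label{r:cep}
Let $r=1$ and $H=H_1$. By convexity, it is enough to extend the traces of the sets $H/K$. So the property holds if every finite $H$-set extends to $G$.

For $K\unlhd H$, the trace of $H/K$ extends if and only if $H\cap\nc K=K$, the normal closure being taken in $G$. Indeed, in any extension $\nc K$ acts trivially and $H/K$ acts faithfully. Conversely, if the equality holds, take a free action of $G/\nc K$. In particular, every subgroup of prime order has the property.
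\end{rem}

We shall need Theorem \ref{B} with several edges.

\begin{te}\label{te:ext}
Let $\GG$ consist of two vertices joined by $r$ edges, with vertex groups $G_1,G_2$ and finite edge groups $H_1,\dots,H_r$. Suppose that $G_1$ is residually finite and stable, that $G_2$ is amenable and stable, and that $H_1,\dots,H_r$ have the trace extension property in $G_2$. Then $\pi_1\GG$ is stable.
\end{te}
\begin{proof}
Write $\tau=(\tau_{H_1},\dots,\tau_{H_r})$. Let $V$ be the space of $r$-tuples of real type vectors of equal size. Let $V_\zz$ be its set of integer points, and $V_+$ its set of points with all coordinates positive. Let $T_i\subseteq V_\zz$ be the monoid of types of finite $G_i$-sets. By the hypothesis and Theorem \ref{te:known}(iii), the closure of the convex cone spanned by $T_2$ contains $V_+$. Hence the cone itself contains $V_+$, and $L=T_2-T_2$ has finite index in $V_\zz$.

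\smallskip
\emph{Claim. If $t_k\in L$ and $t_k/n_k\to t\in V_+$, then $t_k\in T_2$ for almost all $k$.}

Take finitely many elements of $T_2$ generating $L$. Subtracting a small multiple of their sum from $t$ leaves us in $V_+$. So $t=\sum\lambda_ib_i$, where all $\lambda_i>0$ and the $b_i\in T_2$ generate $L$. The vector $t_k-\sum\lfloor\lambda_in_k\rfloor b_i$ lies in $L$ and is $o(n_k)$. It is therefore an integer combination of the $b_i$ with coefficients $o(n_k)$, and the claim follows.

\smallskip
Let $\theta$ be a sofic morphism of $\pi_1\GG$, and put $t^0=\tau(\theta)$. Fix $\beta\in(0,1)$ and a finite set $F\subseteq G_1$ containing the edge groups. Choose $\eta\in(0,\beta)$ so small that the type of any sofic morphism of $G_1$ which is $\eta$-close to $\theta$ on $F$ exceeds $(1-\beta)t^0$ in each coordinate where $t^0$ is positive.

We first correct $G_1$. Let $0<\ve<\eta/2$. Restrict representatives of $\theta|_{G_1}$ to the first $\lfloor(1-\ve)n_k\rfloor$ points, using first return maps. This creates multiplicative errors $O(\ve)$. If $\ve$ is small enough, the uniform form of stability gives actions of $G_1$ on these points which are $\eta/2$-close to $\theta$ on $F$.

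We fill the remaining points in three steps. By residual finiteness, there is a finite $G_1$-set $Z$ with $\tau(Z)\in V_+$: take the union of the sets $P/K$, where $P$ is a finite quotient containing the edge groups and $K$ runs over their subgroups. Add $\lfloor\ve n_k/(2|Z|)\rfloor$ copies of $Z$. Next, add a $G_1$-set of bounded size so that the total type lies in $L$. This is possible because the image of $T_1$ in the finite group $V_\zz/L$ is a subgroup. Finally, add fixed points, whose type also lies in $L$.

We obtain $\rho_1\colon G_1\to\Pi_kS_{n_k}$, which is $\eta$-close to $\theta$ on $F$. Its types $t_k$ lie in $L$, and $t=\lim t_k/n_k$ satisfies $t-(1-\beta)t^0\in V_+$.

We now correct $G_2$. By Theorem \ref{te:known}, $\theta|_{G_2}$ has a lift of the form $X_k\sqcup X_k'$, where $|X_k|=\lfloor(1-\beta)n_k\rfloor$ and the traces of both parts converge to that of $\theta|_{G_2}$. By the claim, $t_k-\tau(X_k)$ is the type of a $G_2$-set $X_k''$, necessarily of size $|X_k'|$. Replacing $X_k'$ by $X_k''$ gives $\rho_2$, which has types $t_k$ and is $\beta$-close to $\theta$ on $G_2$.

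Lemma \ref{l:glue} gives a liftable morphism which is $O(\beta)$-close to $\theta$ on $F$, on $G_2$ and on the stable letters. As $F$ and $\beta$ are arbitrary, Lemma \ref{l:closed} finishes the proof.
\end{proof}

\begin{cor}\label{cor:general}
Let $G_1$ be stable and $G_2$ be amenable, with a common finite subgroup $H$ having the trace extension property in $G_2$. Let $K$ consist of the elements of $H$ which are trivial in every finite quotient of $G_1$. If $G_2/\nc K$ is stable, then $G_1*_HG_2$ is stable.
\end{cor}
\begin{proof}
Let $R$ be the intersection of the finite index subgroups of $G_1$. Since $G_1$ is stable, its sofic morphisms kill $R$, and $G_1/R$ is stable and residually finite. By Remark \ref{r:cep}, $H/K$ embeds in $G_2/\nc K$. It has the trace extension property there, because an action of $G_2$ in which $K$ acts trivially factors through this quotient. Every sofic morphism of $G_1*_HG_2$ factors through $(G_1/R)*_{H/K}(G_2/\nc K)$, which is stable by Theorem \ref{te:ext}.
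\end{proof}

The two hypotheses on the subgroups of $G_2$ in \cite[Theorem 5.20]{AP23} pass to quotients, and for amenable groups they imply stability \cite[Proposition 8.1]{BLT}. So that theorem, and its consequence \cite[Theorem 6.2]{AP23}, are special cases of Corollary \ref{cor:general}.

\section{Constraint stability of a Coxeter group}\label{s:cox}

Let
\[W=\langle s_0,\dots,s_7\mid s_i^2=1\ (0\leqslant i\leqslant7),\ s_{i-1}s_i=s_is_{i-1}\ (1\leqslant i\leqslant7)\rangle.\]
The subgroup $D=\langle s_0,s_7\rangle$ is infinite dihedral.

\begin{te}\label{te:cox}
$W$ is $\vp$-constraint stable for every homomorphism $\vp\colon D\to\Pi_kS_{n_k}$.
\end{te}

We shall perturb a sofic morphism until all its walls are finite, after which it is easy to lift. The idea of cutting an almost action along a sparse network of geodesics comes from the proof of flexible stability of surface groups by Lazarovich, Levit and Minsky \cite{LLM}. Here no points may be added, and $s_0,s_7$ may not be changed.

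\subsection{Walls}
A sofic morphism of $W$ acts on the Loeb space $(X,\mu)$ by \emph{internal} permutations, that is, by ultraproducts of permutations. Recall that every measurable set agrees with an internal set up to a null set. Likewise, a bijection glued from finitely many internal permutations along measurable sets is internal almost everywhere. We ignore null sets, and write $s_i$ also for the corresponding transformation.

We use the following form of the mass transport principle.
\begin{enumerate}
\item[(MT)] For a measurable subrelation of the orbit equivalence relation, a measurable set which meets each class in a finite set meets almost no infinite class.
\end{enumerate}

\begin{de}[Edges, squares, walls]
An \emph{$i$-edge} is an orbit of $s_i$ with two points, labelled by $i$. An \emph{$(i,i+1)$-square} is an orbit of $\langle s_i,s_{i+1}\rangle$ with four points. Its \emph{sides} are its two $i$-edges and its two $(i+1)$-edges. For $1\leqslant i\leqslant6$, put $W_i=\langle s_{i-1},s_i,s_{i+1}\rangle$. An \emph{$i$-wall} is a $W_i$-orbit on which $s_i$ acts non-trivially.
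\end{de}

Since $s_i$ is central in $W_i$, an $i$-wall is a union of $i$-edges. The involutions $s_{i-1}$ and $s_{i+1}$ arrange these edges in a path or a cycle. An infinite wall has at most one edge preserved by $s_{i-1}$ or $s_{i+1}$, so by (MT) it has none. Thus an infinite $i$-wall is a bi-infinite chain of squares, alternately of kinds $(i-1,i)$ and $(i,i+1)$, in which consecutive squares share an $i$-edge. In particular:
\begin{equation}\label{eq:end}
\text{an $i$-wall containing a fixed point of $s_{i-1}$ or $s_{i+1}$ is finite.}
\end{equation}

\begin{lemma}\label{l:random}
Let $U$ be the trivial group or one of the $W_i$. Let $0<\ve<1$, and let $\mathcal B$ be a countable family of measurable sets. There is a $U$-invariant measurable set $A$ such that
\[\mu\{x\in B: g_1x,\dots,g_lx\in A\}=\ve^l\mu(B)\]
whenever $B\in\mathcal B$, $g_1,\dots,g_l\in W$, and the points $g_1x,\dots,g_lx$ lie in distinct $U$-orbits for every $x\in B$.
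\end{lemma}
\begin{proof}
We may take the sets in $\mathcal B$ to be internal, and represent the generators by involutions of $[n_k]$. Fix $m\geqslant1$, and partition $[n_k]$ into blocks as follows. If $U$ is trivial, the blocks are singletons. If $U=W_i$, join two orbits of $s_i$ when $s_{i-1}$ or $s_{i+1}$ maps one onto the other. This graph has degree at most two. Deleting at most $n_k/m$ of its edges splits it into connected pieces with at most $2m$ vertices, and these give the blocks.

Let $A_k$ contain each block independently with probability $\ve$. For each generator $s$ of $U$, we have $|sA_k\triangle A_k|\leqslant(4/m+o(1))n_k$. The blocks are connected and of bounded size, so points in distinct $U$-orbits lie in distinct blocks. Hence the proportion of points of $[n_k]$ corresponding to the left-hand side of the identity has expectation $\ve^l\mu(B)+o(1)$. Its variance is $O(1/n_k)$, since the event at each point is independent of all but boundedly many others.

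By Chebyshev's inequality, we can choose $(A_k)_k$ to satisfy the first $m$ of the countably many required identities. A diagonal argument over $m$ gives $A$.
\end{proof}

We call $A$ an \emph{$\ve$-random union of $U$-orbits}. We always take for $\mathcal B$ a countable $W$-invariant algebra containing the sets $\{x:gx\in Ux\}$, $g\in W$, and all the sets already under consideration. By inclusion-exclusion, finitely many distinct $U$-orbits within a $W$-orbit then lie in $A$ independently with probability $\ve$, conditionally on $\mathcal B$.

\subsection{Making the walls finite}
Let $1\leqslant i\leqslant 6$. To \emph{cut} $s_i$ along a $W_i$-invariant set $A$ is to replace it by the identity on $A$. This gives a new sofic morphism, with the same $s_0$ and $s_7$, in which $s_i$ has moved by at most $\mu(A)$. Each new $j$-wall is contained in an old $j$-wall.

\begin{lemma}\label{l:cut}
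By arbitrarily small cuts, one can achieve either of the following.
\begin{enumerate}[(i)]
\item A set $J$ of positive measure is fixed pointwise by $s_1,\dots,s_6$.
\item For given $i,j\in\{1,\dots,6\}$ with $|i-j|=1$, every infinite $j$-wall meets only finitely many $i$-walls.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $i=1,\dots,6$ in turn, cut $s_i$ along an $\ve$-random union of $W_i$-orbits. The six sets intersect in a set of measure $\ve^6$.

(ii) Cut $s_i$ along an $\ve$-random union $A$ of $W_i$-orbits. Almost every $j$-wall meeting infinitely many $i$-walls meets $A$. A $j$-wall meeting $A$ breaks into walls each containing a fixed point of the new $s_i$, and these are finite by \eqref{eq:end}. The $j$-walls and $i$-walls which avoid $A$ are unchanged.
\end{proof}

Cuts alone do not suffice when walls cross one another infinitely often. In that case we reroute them into $J$.

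\begin{lemma}\label{l:twist}
Every sofic morphism of $W$ is a limit of sofic morphisms with the same restriction to $D$ in which all $5$-walls are finite.
\end{lemma}
\begin{proof}
By Lemma \ref{l:cut}, we may assume that a set $J$ as in (i) exists, and that every infinite $4$-wall meets only finitely many $3$-walls. Let $I$ be the union of the infinite $5$-walls. By \eqref{eq:end}, every $x\in I$ lies on a $4$-edge.

\smallskip
\emph{Step 1: cycles.} A \emph{cycle} is a finite set $Z$ of $3$-edges and $4$-edges, all lying in infinite walls of their own label, such that every square of kind $(2,3)$, $(3,4)$ or $(4,5)$ has an even number of sides in $Z$. We claim that for almost every $x\in I$, either the $4$-wall through $x$ is finite, or the $4$-edge through $x$ belongs to a cycle.

Suppose that this $4$-wall $\alpha$ is infinite. Each of its $(3,4)$-squares lies in a $3$-wall. So some $3$-wall $\beta$ shares infinitely many squares with $\alpha$. Apply (MT) to the relation of lying in the same $3$-wall and the same $4$-wall. It shows that the common squares have no first or last member along $\alpha$. Choose two of them on opposite sides of the $4$-edge through $x$. The $4$-edges of $\alpha$ between these squares and the $3$-edges of $\beta$ between them form a cycle.

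For $x\in I$, define a finite set $N_x\ni x$. In the first case it is the $4$-wall through $x$. In the second, choose a cycle as above, and let $N_x$ be the union of the $(3,4)$-squares with a side in it. The choice can be made measurably, by enumerating the finite subsets of $W$.

\smallskip
\emph{Step 2: a sparse selection.} Fix $\eta>0$. Let $B$ be the set of $x\in I$ such that $N_x$ lies within distance $R$ of $x$ in the Schreier graph, where $R$ is so large that $\mu(I\setminus B)<\eta$. Take an $\ve$-random set of points $A$. Let $B'$ be the set of $x\in A\cap B$ with no other point of $A$ within distance $2R$.

The sets $N_x$, $x\in B'$, are pairwise disjoint and avoid $J$. Their union has measure at most $9^R\ve$, which we make smaller than both $\eta$ and $\mu(J)$. By (MT), almost every $5$-wall meeting $B$ contains infinitely many points of $B$, and hence infinitely many with disjoint $2R$-balls. These points belong to $B'$ independently, each with probability bounded away from zero. So almost every $5$-wall meeting $B$ meets $B'$.

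\smallskip
\emph{Step 3: surgery.} Let $N_f$ and $N_c$ be the unions of the sets $N_x$, $x\in B'$, of the first and second kinds. For $i=3,4$, let $N_i\subseteq N_c$ be the union of the $i$-edges of the selected cycles. The set $N_c$ is invariant under $s_3,s_4$. By the parity condition, $N_3$ is invariant under $s_2,s_3$, and $N_4$ under $s_4,s_5$. Choose an internal involution $\sigma$ exchanging $N_c$ with a subset of $J$. We make three changes.
\begin{enumerate}[(a)]
\item Cut $s_4$ along $N_f$.
\item Transport by $\sigma$ the action of $s_3,s_4$ on $N_c$, of $s_2$ on $N_3$, and of $s_5$ on $N_4$. Elsewhere on $J$, these generators remain trivial.
\item For $i=3,4$, replace $s_i$ by $\sigma s_i$ on $N_i\cup\sigma N_i$.
\end{enumerate}
After (b), we have an action of $\langle s_2,\dots,s_5\rangle$ on $J$, by the invariance just noted. Since $s_1$ and $s_6$ are trivial on $J$, all the relations of $W$ hold.

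Consider (c). The set $N_3\cup\sigma N_3$ is invariant under $\sigma,s_2,s_3$, and these commute on it. So the new $s_3$ is an involution commuting with $s_2$. In the same way, the new $s_4$ is an involution commuting with $s_5$. On $N_c\cup\sigma N_c$, the involution $\sigma$ commutes with $s_3$ and $s_4$ as they stand after (b). So on a square and its copy, the commutator of the new $s_3$ and $s_4$ is $\sigma^j$, where $j$ is the number of sides of the square in the cycle. As $j$ is even, they commute.

We have a new sofic morphism, and each generator has moved by at most $2\eta$. A new $5$-wall meeting $N_f$ contains a fixed point of $s_4$. One meeting $N_4$ also meets $J$, and one meeting $J$ contains a fixed point of $s_6$. By \eqref{eq:end}, an infinite new $5$-wall avoids $N_f\cup N_4\cup J$. Off this set $s_4,s_5,s_6$ are unchanged. Such a wall is therefore an old $5$-wall avoiding $B'\subseteq N_f\cup N_4$, and so it lies in $I\setminus B$. Cutting $s_5$ along the union of these walls costs less than $\eta$ and finishes the proof.
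\end{proof}

\begin{proof}[Proof of Theorem \ref{te:cox}]
Let $\theta$ extend $Q\circ\vp$. By Lemmas \ref{l:closed} and \ref{l:twist}, we may assume that all $5$-walls are finite. If all $i$-walls are finite and $|i-j|=1$, then an infinite $j$-wall is covered by infinitely many $i$-walls. Apply Lemma \ref{l:cut}(ii) successively to
\[(i,j)=(5,6),\ (5,4),\ (4,3),\ (3,2),\ (2,1).\]
Cuts keep finite walls finite. So, by Lemma \ref{l:closed} again, we may assume that all walls are finite.

Represent $s_0,s_7$ by their images under $\vp$, and the other generators by involutions of $[n_k]$. For $i=1,\dots,6$ in turn, replace $s_i$ by the identity on every orbit of $\langle s_{i-1},s_i,s_{i+1}\rangle$ in $[n_k]$ on which it fails to commute with $s_{i-1}$ or with $s_{i+1}$. After this step $s_i$ commutes exactly with both neighbours, so the final result is an action of $W$ extending $\vp_k$.

It remains to see that each step changes $o(n_k)$ points. For fixed $m$, the orbits of size at most $m$ on which commutation fails cover $o(n_k)$ points. The proportion of points of $\supp s_i$ lying in larger orbits converges to the measure of the union of the $i$-walls of size greater than $m$. This measure tends to zero as $m\to\infty$.
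\end{proof}

\begin{cor}\label{cor:attach}
Let $u,v$ be involutions generating an infinite dihedral subgroup of a stable group $G$. Then $G*_DW$, formed by identifying $s_0=u$ and $s_7=v$, is stable.
\end{cor}
\begin{proof}
As in \cite[Theorem 4.9]{AP23}, lift on $G$ first, and then lift on $W$ with the resulting constraint on $D$.
\end{proof}

\begin{ex}
For $m\geqslant9$, the reflection group of a right-angled hyperbolic $m$-gon is stable. Indeed, it has the form $G*_DW$, where $G$ is the right-angled Coxeter group of a path, and such a $G$ is a tree of finite groups.
\end{ex}

\section{Examples of unstable groups}\label{s:unstable}

\subsection{Rigidity of finite actions}
Let $\Lambda=SL_3(\zz)$. Each elementary matrix is inverted by a diagonal involution in $\Lambda$, and hence is a product of two involutions. So $\Lambda$ is generated by finitely many involutions, say $q$ of them. Fix a finite group $A$, and put
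\[\Phi=A*\langle a_1\rangle*\dots*\langle a_q\rangle,\qquad a_i^2=1,\qquad S=A\cup\{a_1,\dots,a_q\}.\]
Let $\pi\colon\Phi\to\Lambda$ kill $A$ and send the $a_i$ to these involutions, and let $N=\ker\pi$.

We use two consequences of property (T), see \cite{BHV}. Every affine isometric action of $\Lambda$ on a real Hilbert space has a fixed point. Also, there is $\kappa$ such that, for every finite transitive $\Lambda$-set $X$,
\begin{equation}\label{eq:exp}
|U|\leqslant\kappa\sum_i|a_iU\setminus U|\quad\text{whenever }U\subseteq X,\ |U|\leqslant|X|/2.
\end{equation}

For such an $X$ and a $\Phi$-set $Y$ with $|Y|<|X|$, define the positive integer
\[\dist(Y,X)=|X|-\max_f\big|\{y\in Y:f(sy)=sf(y)\ \text{for all }s\in S\}\big|,\]
where $f$ runs over the injections $Y\to X$. Since $A$ acts trivially on $X$,
\begin{equation}\label{eq:A}
|\supp_YA|\leqslant\dist(Y,X).
\end{equation}

Becker and Lubotzky \cite{BL} proved the instability of infinite sofic Kazhdan groups by deleting a point from a finite action. The next proposition strengthens their obstruction: relations of $\Lambda$ must fail on a set much larger than the distance to $X$. Its proof uses property (T) to improve an almost invariant subset of a product, an idea found in the work of Kun and Thom \cite{KT}.

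\begin{p}\label{p:rigid}
For every $C>0$ there are $\delta>0$ and a finite set $\mathcal R\subseteq N$ with the following property. Let $X$ be a finite transitive $\Lambda$-set, and let $Y$ be a $\Phi$-set with $|Y|<|X|$ and $\dist(Y,X)\leqslant\delta|X|$. Then, for some $w\in\mathcal R$ and some $i$,
\[|\supp_Y(a_iwa_iw^{-1})|>C\dist(Y,X).\]
\end{p}
\begin{proof}
Suppose not. Then there are pairs $X_k,Y_k$ with $d_k=\dist(Y_k,X_k)=o(|X_k|)$ such that, for each $w\in N$ and each $i$, we have $|\supp_{Y_k}(a_iwa_iw^{-1})|\leqslant Cd_k$ for all large $k$. Identify $Y_k$ with a subset of $X_k$ by an optimal injection. The two actions of an element $g$ of $S$-length $|g|$ disagree on at most $|g|d_k$ points of $Y_k$.

\smallskip
\emph{Step 1: a bound uniform over $N$.} Fix $w\in N$, and let $U=\supp_{Y_k}w$. Then $|U|\leqslant|w|d_k\leqslant|X_k|/2$ for almost all $k$. Working in $Y_k$, if $y\in U$ and $a_iy\notin U$, then $wa_iy=a_iy\neq a_iwy$. So there are at most $Cd_k$ such points $y$. For the action on $X_k$, this gives $|a_iU\setminus U|\leqslant(C+1)d_k$. By \eqref{eq:exp},
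\begin{equation}\label{eq:bounded}
|\supp_{Y_k}w|\leqslant\kappa q(C+1)d_k\quad\text{for almost all }k.
\end{equation}

\smallskip
\emph{Step 2: a fixed point.} Let $\Phi$ act diagonally on $X_k\times Y_k$, and let $\Delta_k=\{(y,y):y\in Y_k\}$. The number $|g\Delta_k\triangle\Delta_k|$ is twice the number of points of $Y_k$ where the two actions of $g$ disagree. Let $\mathcal H$ be the ultraproduct of the real Hilbert spaces $\ell^2(X_k\times Y_k)$, with squared norms divided by $d_k$. The formula
\[g\cdot(\xi_k)_k=(g\xi_k+g1_{\Delta_k}-1_{\Delta_k})_k\]
defines an affine isometric action of $\Phi$ on $\mathcal H$. By \eqref{eq:bounded}, the $N$-orbit of $0$ is bounded. So the fixed points of $N$ form a non-empty closed affine subspace, on which $\Phi$ acts through $\Lambda$. Hence $\Phi$ has a fixed point $(\xi_k)_k$. In the unnormalised norms, the functions $f_k=1_{\Delta_k}+\xi_k$ satisfy
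\[\|f_k-1_{\Delta_k}\|_2^2=O(d_k),\qquad\|sf_k-f_k\|_2^2=o(d_k)\quad(s\in S).\]

\smallskip
\emph{Step 3: rounding.} Let $\bar f_k$ be $f_k$ truncated to the interval $[1/3,2/3]$. It agrees with the truncation of $1_{\Delta_k}$ outside $O(d_k)$ points. Thus $s\bar f_k-\bar f_k$ is supported on $O(d_k)$ points, and the Cauchy--Schwarz inequality gives $\|s\bar f_k-\bar f_k\|_1=o(d_k)$. Averaging over $t\in(1/3,2/3)$, we find level sets $\Sigma_k=\{f_k>t_k\}$ with
\begin{equation}\label{eq:level}
|\Sigma_k\triangle\Delta_k|=O(d_k),\qquad|s\Sigma_k\triangle\Sigma_k|=o(d_k)\quad(s\in S).
\end{equation}
For $\Sigma\subseteq X_k\times Y_k$, let $\Sigma'$ consist of the points of $\Sigma$ which are alone in their row and in their column. This operation commutes with $\Phi$ and fixes $\Delta_k$. Adding a point to $\Sigma$ changes $\Sigma'$ in at most three points. So $\Sigma_k'$ also satisfies \eqref{eq:level}.

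The set $\Sigma_k'$ is the graph of a bijection between subsets $Y_k'\subseteq Y_k$ and $X_k'\subseteq X_k$. By \eqref{eq:level}, the complement $X_k\setminus X_k'$ has size $O(d_k)=o(|X_k|)$ and boundary $o(d_k)$. By \eqref{eq:exp}, its size is $o(d_k)$. Since $|Y_k|<|X_k|$, the bijection extends to an injection $Y_k\to X_k$. By \eqref{eq:level}, this injection commutes with $S$ at all but $o(d_k)$ points of $Y_k'$. Hence $\dist(Y_k,X_k)=o(d_k)$, which is absurd.
\end{proof}

\subsection{A stable group with constrained lifts}
Given $A$ and $C$, take the set $\mathcal R$ of Proposition \ref{p:rigid} for the constant $7C$. For each $w\in\mathcal R$ and each $i$ with $wa_iw^{-1}\neq a_i$, amalgamate a copy of $W$ to $\Phi$ by identifying
\[s_0=a_i,\qquad s_7=wa_iw^{-1}.\]
These two involutions generate an infinite dihedral group, because $\langle a_i\rangle$ is a maximal finite subgroup of $\Phi$. Call the resulting group $\Gamma(A,C)$. Let $e_1,\dots,e_r$ be the list of the involutions $s_{j-1}s_j$, $1\leqslant j\leqslant7$, from all the copies of $W$.

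\begin{p}\label{p:gamma}
The group $\Gamma=\Gamma(A,C)$ is finitely presented, stable and residually finite. It has a sofic morphism $\theta$, trivial on $A$ and on every $e_j$, all of whose lifts $\rho$ satisfy
\begin{equation}\label{eq:pay}
\max_j|\supp\rho_k(e_j)|>C\,|\supp\rho_k(A)|\quad\text{for almost all }k.
\end{equation}
\end{p}
\begin{proof}
The free product $\Phi$ is stable, so $\Gamma$ is stable by Corollary \ref{cor:attach}. Amalgams of sofic groups over amenable subgroups are sofic \cite{ES,Pa}. So $\Gamma$ is sofic, and hence residually finite.

Extend $\pi$ to $\Gamma$ by sending all the generators of each copy of $W$ to the corresponding $\pi(a_i)$. This kills every $e_j$. The actions of $\Gamma$ on $X_k=SL_3(\zz/k\zz)$ define a sofic morphism $\theta$, which we regard as taking values in the ultraproduct for $n_k=|X_k|-1$.

A lift of $\theta$ gives $\Gamma$-sets $Y_k$ with $|Y_k|<|X_k|$ and $\dist(Y_k,X_k)=o(|X_k|)$. In each copy of $W$,
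\[a_iwa_iw^{-1}=s_0s_7=(s_0s_1)(s_1s_2)\cdots(s_6s_7).\]
Proposition \ref{p:rigid} therefore gives $7\max_j|\supp_{Y_k}e_j|>7C\dist(Y_k,X_k)$. Now use \eqref{eq:A}.
\end{proof}

Below, we attach further vertex groups to $\Gamma$ along subgroups of $\ker\theta$. Then $\theta$ extends to the new group, trivially on the new vertex groups and stable letters. By \eqref{eq:pay}, \emph{the new group is not stable if every $e_j$ is a product of at most $C$ conjugates of elements of $A$ in it.} We also use the standard fact that a finite graph of residually finite groups with finite edge groups has residually finite fundamental group.

\subsection{Amalgams}
Let $B$ be a finite group with an involution $c$. Let $E=\zz_2^r$ have basis $\epsilon_1,\dots,\epsilon_r$, and identify $E$ with the central subgroup of constant functions in the wreath product $E\wr B$. Put $M=A\times(E\wr B)$. Let $G(A,B,C)$ be the fundamental group of the graph with vertex groups $\Gamma(A,C)$ and $M$, and $r+1$ edges. One edge identifies the two copies of $A$, and the others identify $e_j$ with $\epsilon_j$.

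\begin{lemma}\label{l:G}
The group $G(A,B,C)$ is finitely presented, residually finite and stable. In it, every $e_j$ is a product of two conjugates of $c$.
\end{lemma}
\begin{proof}
Given actions of $A,\langle\epsilon_1\rangle,\dots,\langle\epsilon_r\rangle$, form the product action of $A\times E$ and induce it to $M$. Coset representatives can be chosen in $E\wr B$, which centralises $A\times E$. So the induced action restricts to a union of copies of the product action. Thus the edge groups have the trace extension property in $M$, and Theorem \ref{te:ext} gives stability.

Let $f\colon B\to E$ equal $\epsilon_j$ on a transversal of $\langle c\rangle\backslash B$, and be trivial elsewhere. Then $\epsilon_j=fcf^{-1}c$, and $e_j$ is conjugate to $\epsilon_j$.
\end{proof}

\begin{te}\label{te:necessary}
Let $H$ be a finite subgroup of a group $G_2$, and suppose that $H\cap\nc K\neq K$ for some $K\unlhd H$. Then there is a finitely presented, residually finite, stable group $G_1\geqslant H$ such that $G_1*_HG_2$ is not stable.
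\end{te}
\begin{proof}
Choose $z\in H\setminus K$ which is a product of $C_1$ conjugates in $G_2$ of elements of $K$. Embed $H/K$ in a simple alternating group $B$, and write $\bar h\in B$ for the image of $h\in H$. An involution $c\in B$ is a product of $C_2$ conjugates of $\bar z$, for some $C_2$. Let $A$ be a copy of $H$, and put
\[C=2C_2(C_1+1),\qquad G_1=G(A,B,C).\]
Embed $H$ in $A\times B\leqslant M\leqslant G_1$ by $h\mapsto(h,\bar h)$. This sends $K$ into $A$.

In $G_1*_HG_2$, the element $(z,\bar z)$ is a product of $C_1$ conjugates of elements of $A$. So $(1,\bar z)$ is a product of $C_1+1$ of them, and $c$ is a product of $C_2(C_1+1)$. By Lemma \ref{l:G}, every $e_j$ is a product of $C$ of them. Since $\theta$ extends to the amalgam, the amalgam is not stable.
\end{proof}

\begin{cor}\label{cor:dih}
Let $H=\zz_2\times\zz_2$ be a subgroup of the dihedral group $G_2$ of order $8$. For some finitely presented, residually finite, stable $G_1\geqslant H$, the group $G_1*_HG_2$ is flexibly stable but not stable.
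\end{cor}
\begin{proof}
A non-central subgroup $K\leqslant H$ of order two has normal closure $H$. Apply Theorems \ref{te:necessary} and \ref{te:flex}.
\end{proof}

This amalgam is finitely presented and residually finite, which proves Corollary \ref{D}.

\begin{te}\label{te:iff}
Let $H$ be a finite abelian subgroup of an amenable group $G_2$. The following are equivalent.
\begin{enumerate}[(i)]
\item $G_1*_HG_2$ is stable for every residually finite stable $G_1\geqslant H$.
\item $G_2$ is stable, and $H\cap\nc K=K$ for every $K\leqslant H$.
\item $G_2$ is stable, and $H$ has the trace extension property in $G_2$.
\end{enumerate}
\end{te}
\begin{proof}
Assume (i). Taking $G_1=H$ shows that $G_2$ is stable, and Theorem \ref{te:necessary} gives the rest of (ii). Remark \ref{r:cep} gives (ii)$\Rightarrow$(iii), and Theorem \ref{te:ext} gives (iii)$\Rightarrow$(i).
\end{proof}

\begin{te}\label{te:retract}
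Let $A=\langle h\rangle$ and $B=\langle c\rangle$ have order two, and let $G=G(A,B,2)$. Then $H=\langle h,c\rangle$ is a retract of the stable group $G$. If $G'$ is a second copy of $G$, then the amalgam $G*_HG'$ defined by $h=c'$, $c=h'$ is not stable.
\end{te}
\begin{proof}
A retraction is obtained by killing the $a_i$, the copies of $W$, the base of $E\wr B$ and the stable letters. The morphism $\theta$ extends to $G$, trivially on $H$, so two copies of it define a sofic morphism of the amalgam. By \eqref{eq:pay} and Lemma \ref{l:G}, a lift would satisfy
\[2|\supp c|\geqslant\max_j|\supp e_j|>2|\supp h|\]
for almost all $k$. The second copy gives $|\supp c'|>|\supp h'|$, which is the opposite inequality.
\end{proof}

\subsection{Semidirect products}

\begin{te}\label{te:semi}
There is a finitely presented, residually finite, stable group $G_0$ such that a semidirect product $G_0\rtimes\zz_2$ is not stable.
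\end{te}
\begin{proof}
Let $A=\langle h\rangle$ have order two, and let $\Gamma=\Gamma(A,4)$. Let $B$ be the direct product of $r$ copies of the alternating group on four points. In its $j$-th factor, choose an involution $\epsilon_j$ and write it as a commutator $[x_j,y_j]$. Let $M=(B\times B)\rtimes\langle h\rangle$, where $h$ exchanges the two factors. Let $G$ be the fundamental group of the graph with vertex groups $\Gamma$ and $M$, whose edges identify the two copies of $h$ and, for each $j$, identify $e_j$ with $(\epsilon_j,1)$.

The element $(x_j,x_j^{-1})=(x_j,1)h(x_j,1)^{-1}h$ is a product of two conjugates of $h$. Hence
\[(\epsilon_j,1)=[(x_j,x_j^{-1}),(y_j,1)]\]
is a product of four. So $G$ is not stable.

There is a retraction $G\to\langle h\rangle$ killing the $a_i$, the copies of $W$, the group $B\times B$ and the stable letters. Let $G_0$ be its kernel, so that $G=G_0\rtimes\langle h\rangle$. We describe $G_0$ by passing to the corresponding double covers of graphs of groups.

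The group $\Phi\cap G_0$ is a free product of $2q$ groups of order two. The group $\Gamma_0=\Gamma\cap G_0$ is obtained from it by amalgamating two copies of each $W$ along infinite dihedral subgroups. Thus $\Gamma_0$ is stable by Corollary \ref{cor:attach}, and it is residually finite as a subgroup of $\Gamma$.

In turn, $G_0$ is the fundamental group of a graph with vertex groups $\Gamma_0$ and $B\times B$, and $2r+1$ edges joining them. One edge group is trivial. The others are generated by the elements $(\epsilon_j,1)$ and $(1,\epsilon_j)$, which lie in distinct direct factors of $B\times B$. By Remark \ref{r:cep}, each has the trace extension property in its own factor. Taking product actions, they have it jointly in $B\times B$. By Theorem \ref{te:ext}, $G_0$ is stable. It is finitely presented and residually finite because $G$ is.
\end{proof}

\section{Further results and questions}\label{s:open}

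\subsection{Non-sofic vertex groups}
The existence of non-sofic groups was announced in \cite{OAI}, see also \cite{FF}. It is used only here, to show that Theorem \ref{te:flex} needs a residual hypothesis.

\begin{p}\label{p:nonsofic}
The existence of a non-sofic group implies that some amalgam of two stable groups over a finite subgroup is not flexibly stable.
\end{p}
\begin{proof}
Start with the free product of five groups of order two, generated by $a_1,a_2,a_3,b_1,b_2$. For all $i,j$, amalgamate a copy of $W$ along $s_0=a_i$, $s_7=b_ja_ib_j$. As before, the result $\Gamma$ is stable and residually finite. Let $e_1,\dots,e_r$ list the elements $s_{l-1}s_l$ of all the copies. Killing them gives
\[\Lambda'=(\zz_2*\zz_2*\zz_2)\times(\zz_2*\zz_2).\]
This group contains $\mathbb F_2\times\zz$ with finite index, so it is not flexibly stable \cite[Theorem A and Lemma 3.3]{Io}.

Join $\Gamma$ to $H=\zz_2^r$ by $r$ edges, identifying the $e_j$ with a basis of $H$. The resulting group $G_1$ is stable by Theorem \ref{te:ext}. Let $G_2$ be a countable simple group containing $H$ and a non-sofic group. All sofic morphisms and all finite actions of $G_2$ are trivial, so $G_2$ is stable.

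Killing $G_2$ in $G_1*_HG_2$ gives $\Lambda'*\mathbb F_{r-1}$. Any sofic morphism of $\Lambda'$ pulls back to the amalgam. A flexible lift of this pullback would factor through $\Lambda'*\mathbb F_{r-1}$, and would restrict to a flexible lift on $\Lambda'$. So the amalgam is not flexibly stable.
\end{proof}

\subsection{Open questions}
For non-abelian $H$, a gap remains between Theorems \ref{te:ext} and \ref{te:necessary}. The first requires the trace of every $H/K$ to extend, while the second shows this to be necessary only for normal $K$.

\begin{qu}
Are conditions (i) and (iii) of Theorem \ref{te:iff} equivalent for every finite group $H$?
\end{qu}

Theorem \ref{te:semi} shows that stability does not pass to finite extensions. Our methods do not decide the other direction.

\begin{qu}
Is every finite index subgroup of a stable group stable?
\end{qu}

Finally, all our counterexamples contain torsion, which is used in an essential way.

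\begin{qu}
Is there a torsion-free group which is flexibly stable but not stable?
\end{qu}

\begin{thebibliography}{LLM19}

\bibitem[AP15]{AP15} G. Arzhantseva and L. P\u aunescu, \emph{Almost commuting permutations are near commuting permutations}, J. Funct. Anal. \textbf{269} (2015), 745--757.

\bibitem[AP18]{AP18} G. Arzhantseva and L. P\u aunescu, \emph{Constraint metric approximations and equations in groups}, J. Algebra \textbf{516} (2018), 329--351.

\bibitem[AP23]{AP23} G. Arzhantseva and L. P\u aunescu, \emph{Constraint stability in permutations and action traces}, arXiv:2304.07656.

\bibitem[BL20]{BL} O. Becker and A. Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. \textbf{278} (2020), 108298.

\bibitem[BLT19]{BLT} O. Becker, A. Lubotzky and A. Thom, \emph{Stability and invariant random subgroups}, Duke Math. J. \textbf{168} (2019), 2207--2234.

\bibitem[BHV08]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

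\bibitem[ES11]{ES} G. Elek and E. Szab\'o, \emph{Sofic representations of amenable groups}, Proc. Amer. Math. Soc. \textbf{139} (2011), 4285--4291.

\bibitem[FF26]{FF} F. Fournier-Facio, \emph{A torsion-free non-sofic group}, arXiv:2608.02025.

\bibitem[GS23]{GS} M. Gerasimova and K. Shchepin, \emph{Stability of amalgamated free products and HNN extensions}, arXiv:2305.08720.

\bibitem[GR09]{GR} L. Glebsky and L. M. Rivera, \emph{Almost solutions of equations in permutations}, Taiwanese J. Math. \textbf{13} (2009), 493--500.

\bibitem[Ioa20]{Io} A. Ioana, \emph{Stability for product groups and property $(\tau)$}, J. Funct. Anal. \textbf{279} (2020), 108729.

\bibitem[KT19]{KT} G. Kun and A. Thom, \emph{Inapproximability of actions and Kazhdan's property (T)}, arXiv:1901.03963.

\bibitem[LL23]{LL} N. Lazarovich and A. Levit, \emph{Virtually free groups are stable in permutations}, Groups Geom. Dyn. \textbf{17} (2023), 1417--1434.

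\bibitem[LLM19]{LLM} N. Lazarovich, A. Levit and Y. Minsky, \emph{Surface groups are flexibly stable}, arXiv:1901.07182.

\bibitem[NS13]{NS} I. Newman and C. Sohler, \emph{Every property of hyperfinite graphs is testable}, SIAM J. Comput. \textbf{42} (2013), 1095--1112.

\bibitem[Ope26]{OAI} OpenAI, \emph{Non-sofic groups exist}, 2026, \url{https://openai.com/index/ten-advances-in-mathematics/}.

\bibitem[P\u au11]{Pa} L. P\u aunescu, \emph{On sofic actions and equivalence relations}, J. Funct. Anal. \textbf{261} (2011), 2461--2485.

\bibitem[Zhe19]{Zh} T. Zheng, \emph{On rigid stabilizers and invariant random subgroups of groups of homeomorphisms}, arXiv:1901.04428.

\end{thebibliography}
\end{document}
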